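# Exact multifractal spectrum of the intermediate quantum map on a random momentum grid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limit law of the eigenvectors of the intermediate quantum map, for every rational parameter $\gamma=m/b$, in the ensemble where both the phases and the momentum grid follow the Liouville measure. The eigenvector intensity converges to a normalized Gaussian multiplicative chaos whose law depends only on $b$, for all matrices except an exponentially small fraction. The linear law $D_q=1-q/b$, previously a numerical and semi-heuristic approximation, is then exact. It holds for typical eigenvectors when $|q|\le\sqrt b$, and on average when $0<q\le(b+1)/2$. The result extends to random grids that stay close to the regular one. For the exactly regular grid it remains a conjecture.

## I. INTRODUCTION

Wave functions at an Anderson transition are multifractal, but their exponents are rarely known exactly [1]. A parabolic spectrum was obtained for a zero mode of Dirac fermions in a random gauge field, where the wave function is explicitly the exponential of a Gaussian field [2]. Whether such a law holds at the quantum Hall transition is still being investigated [3].

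The intermediate quantum map [4,5] is one of the simplest critical models. Martin, García-Mata, Giraud and Georgeot [6] computed its exponents numerically. For $\gamma=1/b$ they found that $D_q\approx1-q/b$ over a surprisingly wide range, even at $b=3$, and that the symmetry of the exponents fails outside this range. We know of no published exact determination of the spectrum at fixed $b$.

Here we obtain the full limit law of the eigenvectors, and hence the exponents. We work in the ensemble that Bogomolny, Giraud and Schmit [7] introduced to derive the spectral statistics of this map. In it the momentum grid is random as well as the phases. The simulations of Ref. [6] use the regular grid, which our theorem approaches but does not cover.

Section II recalls earlier work and Section III defines the models. Section IV derives and solves a closed identity for the eigenvector intensity. Section V gives the limit theorem and the exponents.

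## II. EARLIER RESULTS AND CONJECTURES

A normalized eigenvector $\psi$, with components at points $x_1,\dots,x_N$ of the circle, defines the measure $\nu_\psi=\sum_j|\psi_j|^2\delta_{x_j}$. Cut the circle into $b/\ell$ equal boxes, with $\ell$ a negative power of 2, and put $P_q=\sum_I\nu_\psi(I)^q$. The box-counting exponents are defined by

$$\langle P_q\rangle=\ell^{\tau_q+o(1)},\qquad P_q=\ell^{\tau_q^{\rm typ}+o(1)}\ \text{ in probability}.\tag{1}$$

We always take $N\to\infty$ first and $\ell\to0$ afterwards. The dimensions are $D_q=\tau_q/(q-1)$, and similarly for $D_q^{\rm typ}$.

At Anderson transitions one expects $\tau_q^{\rm typ}$ to equal $\tau_q$ on an interval $[q_-,q_+]$, and to equal $q\alpha_\pm$ outside it [1]. The tail exponent $x_q$ of the law of $P_q$ should satisfy $x_q\tau_q^{\rm typ}=\tau_{qx_q}$ [8]. The anomalous exponents $\Delta_q=\tau_q-q+1$ should satisfy $\Delta_q=\Delta_{1-q}$ [9].

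For the intermediate map, the linear law was proposed semi-heuristically in Ref. [10]. Later work gave expansions near strong and weak multifractality [11,12], and the conjecture that $1-D_1$ equals the level compressibility [11]. Mechanisms for the violation of the symmetry were studied in Ref. [13].

We will use three known facts about Gaussian multiplicative chaos [14,15]. Let $X$ be the centered Gaussian field on the circle with covariance $-(2/b)\ln|e^{i\theta}-e^{i\theta'}|$. Let $M$ be the chaos $e^X d\theta/2\pi$, renormalized so that its total mass $|M|$ has mean 1.

**(C1)** $M$ has full support and no atoms. For every real $s<b$ and every arc $I$ of length $2\pi\ell$,

$$E|M|^s<\infty,\qquad E\,M(I)^s\asymp\ell^{\xi(s)},\qquad \xi(s)=s-s(s-1)/b .$$

Weighting the law by $M(dy)$ multiplies $M$ by $|e^{i\theta}-e^{iy}|^{-2/b}$.

**(C2)** For $|t|<\sqrt b$, the chaos $M_t$ of the field $tX$ is nonzero. At $M_t$-almost every point, $M$ has local exponent $1+(1-2t)/b$ and $M_t$ has local exponent $1-t^2/b$.

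For a probability measure $\mu$ on the circle, write $\mu(g)=\int g\,d\mu$ and $k_z(\theta)=(e^{i\theta}+z)/(e^{i\theta}-z)$. Its Schur function $\sigma=\sigma^{(0)}$ and Verblunsky coefficients $a_j$ are defined by

$$\mu(k_z)=\frac{1+z\sigma(z)}{1-z\sigma(z)},\qquad a_j=\sigma^{(j)}(0),\qquad z\sigma^{(j+1)}=\frac{\sigma^{(j)}-a_j}{1-\bar a_j\sigma^{(j)}}.\tag{2}$$

These coefficients determine $\mu$.

**(C3)** (Chhaibi and Najnudel [15].) The coefficients of $M/|M|$ are independent and rotation invariant, with $|a_j|^2\sim{\rm Beta}(1,b(j+1))$. Moreover

$$|M|=\prod_{j\ge0}\frac{1-1/(b(j+1))}{1-|a_j|^2}.$$

## III. MODELS

### A. Intermediate map and Liouville ensemble

Fix $\gamma=m/b$ in lowest terms with $b\ge2$, and let $\zeta=e^{2\pi i\gamma}$. Assume $b\nmid N$, since otherwise the map only permutes momenta up to phases.

Call a grid $\{x_j\}$ *admissible* if its points alternate on the circle with the shifted points $x_j+2\pi\gamma$. For such a grid the matrix

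$$U_{jk}=\frac{e^{i\phi_j}\sqrt{A_j^+A_k^-}}{1-\zeta e^{i(x_j-x_k)}},\qquad A_j^\pm=\frac{\prod_l|1-\zeta^{\pm1}e^{i(x_j-x_l)}|}{\prod_{l\ne j}|1-e^{i(x_j-x_l)}|}\tag{3}$$

is unitary [7]. For $x_j=2\pi j/N$ and uniform phases it is the random intermediate map of Refs. [5,6]. In the *Liouville ensemble* [7], the phases are independent and uniform, and the grid has the normalized Lebesgue measure on admissible grids.

Put $T={\rm diag}(e^{ix_j})$. We use the self-duality of the Ruijsenaars–Schneider system [7,16]:

**(D)** In the Liouville ensemble, the pairs $(T,U)$ and $(U^{-1},T)$ have the same law up to simultaneous conjugation.

For generic $\gamma$, this holds because $(x,\phi)$ are Darboux coordinates and the exchange is symplectic [16]. It extends to our rational values because the law of the pair is continuous in $\gamma$ while $N\gamma\notin\mathbb Z$.

Now $\nu_\psi$ is the spectral measure of $T$ at an eigenvector of $U$. By (D), the $N$ measures $\nu_\psi$ have the same joint law as the spectral measures of $U$ at the $N$ basis vectors.

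### B. Labels

The following encoding is a version of the interlacing description of Refs. [5,17]. Write $x_j=t_j+2\pi\gamma s_j$ modulo $2\pi$, with $0\le t_1<\dots<t_N<2\pi/b$ and *labels* $s_j\in\mathbb Z_b$.

On the arc $2\pi\gamma(s+1)+[0,2\pi/b)$, shifted points have label $s$ and unshifted points have label $s+1$. Set $\epsilon_s(t)=+$ if the next point after $2\pi\gamma(s+1)+t$ is a shifted one, and $\epsilon_s(t)=-$ otherwise.

Alternation means that a point with label $s$ moves a minus sign from $s-1$ to $s$, where there was a plus sign. The labels thus describe a path of $r$ particles hopping with exclusion on the ring $\mathbb Z_b$. The arcs match at their ends exactly when

$$\epsilon_s(2\pi/b)=\epsilon_{s+\bar m}(0),\qquad m\bar m\equiv1\pmod b .$$

This forces $r\equiv-mN\pmod b$, so $0<r<b$.

In the Liouville ensemble, the $t_j$ are therefore ordered independent uniform points. The path is independent of them and uniform among paths obeying the matching condition.

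The exclusion graph is strongly connected and has period $b$. Its cyclic classes are given by the sum of the particle positions modulo $b$. If $\Lambda$ is its Perron eigenvalue, the number of allowed paths is of order $\Lambda^N$. The stationary Markov chain of maximal entropy gives every path of length $N$ a probability of order $\Lambda^{-N}$.

Let $\mathbb G$ be the law on $\mathbb Z$ of this chain, together with independent exponential gaps $t_{j+1}-t_j$ and independent uniform phases. It is invariant under rotation of the labels.

### C. An auxiliary Hermitian model

We also use a spin system of Gibbons–Hermsen type [18]. Fix signs $\epsilon_0,\dots,\epsilon_{b-1}$, of which $r$ are negative. Take a unitary $n\times n$ matrix $W$, a Hermitian matrix $H_0$ and vectors $v_s\in\mathbb C^n$. Set $H_{s+1}=H_s+\epsilon_sv_sv_s^*$ and consider the measure

$$\Omega\;\delta(WH_0W^*-H_b)\,dW\,dH_0\prod_{s<b}dv_s,\qquad \Omega=\exp\Big(-\sum_{s<b}{\rm Tr}\,H_s^2\Big).\tag{4}$$

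The delta function is defined by the coarea formula on the real-analytic manifold where the constraints are independent. We keep the components containing points at which all spectra are simple and consecutive spectra are disjoint. Such points have full measure in these components.

Let $t^{(s)}$ be the spectrum of $H_s$, and let $V$ denote the absolute Vandermonde determinant. In the eigenbasis of $H_s$,

$$|v_{s,j}|^2=\frac{\prod_k|t^{(s+1)}_k-t^{(s)}_j|}{\prod_{k\ne j}|t^{(s)}_k-t^{(s)}_j|}.$$

By Cauchy's determinant, $dv_s$ is proportional to $V(t^{(s+1)})/V(t^{(s)})\;dt^{(s+1)}$ on interlacing spectra, times $n$ uniform phases.

The measure $dH_0$ contributes $V(t^{(0)})^2$. Integration over $W$ contributes $\delta(t^{(b)}-t^{(0)})/V(t^{(0)})^2$ and $n$ more uniform phases. All Vandermonde factors cancel.

After normalization, the $bn$ eigenvalues of $H_0,\dots,H_{b-1}$ are thus ordered independent Gaussian points. Their labels form an independent uniform path from $\epsilon$ to $\epsilon$.

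The eigenvectors of $H_{s+1}$ have components proportional to $v_{s,j}/(t^{(s)}_j-t^{(s+1)}_k)$. Hence, in the eigenbasis of $H_0$ and up to diagonal conjugation,

$$W=E_0O_0E_1O_1\cdots E_{b-1}O_{b-1}.\tag{5}$$

Here the $E_s$ are independent diagonal matrices of uniform phases. The orthogonal Cauchy matrix $O_s$ has rows of label $s$ and columns of label $s+1$.

We mark an eigenvector $e$ of $H_0$ uniformly at random, and denote by $\mu_n$ the spectral measure of $W$ at $e$.

## IV. ANALYTICAL METHODS

### A. Local limit

**Lemma 1.** Suppose a law on $N$ steps has relative entropy $o(N)$ with respect to $\mathbb G$. Seen from a uniformly chosen index, the sequence converges in law to $\mathbb G$.

*Proof.* By the chain rule, the relative entropy of one step given its past tends to zero on average over the index. By Pinsker's inequality, every limit point follows the transition kernel of $\mathbb G$. Every limit point is also stationary, and the irreducible chain has only one stationary law. ∎

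**Lemma 2.** There is a random probability measure $\mu$, whose law depends only on $b$ and $r$, with two properties.

1. $\mu_n\to\mu$ in law.
2. Suppose the labels, phases and gaps of (3), seen from a random index $j$, converge in law to $\mathbb G$, after a common rescaling of the gaps by a factor tending to infinity. Then the spectral measure of $U$ at basis vector $j$ converges in law to the lift of $\mu$.

The *lift* is the measure invariant under rotation by $2\pi/b$ whose image under $x\mapsto bx$ is $\mu$.

*Proof.* For $s_k=s_j+1$, consider

$$w_{jk}=\prod_{l\ne k:\ s_l=s_k}\frac{|t_j-t_l|}{|t_k-t_l|}\ \prod_{l\ne j:\ s_l=s_j}\frac{|t_k-t_l|}{|t_j-t_l|}.\tag{6}$$

This is the squared entry of $O_s$. The squared modulus $|U_{jk}|^2$ is the same product with chord distances, taken over all unshifted and shifted grid points.

Outside a window around $t_j$ and $t_k$, the logarithm of either product is an alternating sum of values of $\ln(|t_j-t|/|t_k-t|)$, or of its chord version. This function is monotone on each side of the window. The sum is therefore $O(|t_j-t_k|/R)$, where $R$ is the distance to the edge of the window.

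Consequently (6) converges under $\mathbb G$, and local convergence implies convergence of the entries. Up to a constant phase, the limit entries are

$$\mathsf U_{jk}=e^{i\phi_j}\,{\rm sgn}(t_j-t_k)\sqrt{w_{jk}}\qquad(s_k=s_j+1).$$

We put $\mathsf U_{jk}=0$ for all other pairs.

We next show that no weight escapes from a row. Let $h$ be the meromorphic Herglotz function with zeros at the points of label $s$ and poles at those of label $s+1$:

$$h(z)=\exp\int\Big(\frac1{t-z}-\frac t{1+t^2}\Big)\chi(t)\,dt,\qquad\chi=\mathbf 1_{\{\epsilon_s=+\}} .$$

Its derivative has the form $h'(z)=c+\sum_k c_k/(t_k-z)^2$, and $w_{jk}=c_k/[(t_k-t_j)^2h'(t_j)]$.

By the ergodic theorem, $\chi$ has the same mean on both half-lines. Thus

$$y\,\partial_y\ln|h(iy)|=-\int\frac{2u\,\chi(yu)}{(1+u^2)^2}\,du\longrightarrow0\qquad(y\to\infty).$$

So $|h(iy)|=y^{o(1)}$, which gives $c=0$ and $\sum_kw_{jk}=1$.

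The finite matrices also have unit rows, so their rows converge in $\ell^2$. Their adjoints converge strongly, and the diagonal entries of all their powers converge jointly.

Since $\mathsf U$ shifts labels by one, $(\mathsf U^k)_{00}=0$ unless $b\mid k$. Let $\mu$ be the measure with moments $(\mathsf U^{bk})_{00}$, $k\ge0$. This proves part 2.

For part 1, Lemma 1 applies to the path and phases of the auxiliary model. The neighboring gaps of Gaussian order statistics become independent exponentials after rescaling. Conditioning on the label of the marked point is harmless by rotation invariance. Equation (5) then gives the same limit. ∎

### B. A closed identity

For smooth functions $u,g$ define

$$B(u,g)=\frac12\iint\cot\frac{\theta-\theta'}2\,\big[u(\theta)g(\theta')-u(\theta')g(\theta)\big]\,d\mu(\theta)\,d\mu(\theta').\tag{7}$$

Let $Y_g$ be the derivation acting on moments by

$$Y_g\,\mu(u)=B(u,g)-\mu(u)B(1,g).$$

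For trigonometric polynomials $u$ and $g$, this is a polynomial in the moments of $\mu$.

**Lemma 3.** For every trigonometric polynomial $g$ and every smooth function $\Phi$ of finitely many moments,

$$E[Y_g\Phi]=-b\,E[\Phi\,\mu(g')].\tag{8}$$

*Proof.* By linearity we may assume $g>0$. We work in the auxiliary model and write $\mu$ for $\mu_n$. As a function of $W$, $g$ is evaluated at the eigenangles.

Let $y$ be the marked eigenvalue and put $K_s=H_s-y$, so that $K_0e=0$. The marked measure is $\Omega\,dy\,d\mathfrak m$, where

$$d\mathfrak m=\delta(WK_0W^*-K_b)\,\delta(\lambda(K_0))\,dW\,dK_0\prod_s dv_s$$

and $\lambda(K_0)$ is the eigenvalue near zero. We combine two transformations, both leaving $y$ fixed.

*Rotation.* The map $R_t:W\mapsto We^{it\,ee^*}$ preserves Haar measure and $WK_0W^*$. Hence it preserves $\mathfrak m$. Differentiating $\langle e,W^ke\rangle$ shows that it moves $\mu(u)$ at the rate $B(u,1)$. It moves ${\rm Tr}\,u(W)$ at the rate $\mu(u')$.

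*Congruence.* Put $G=g(W)^{-1/2}$, and let $C$ send $K_0\mapsto GK_0G$ and $v_s\mapsto Gv_s$. The kernel vector becomes proportional to $G^{-1}e$, so $\mu$ becomes $g\mu/\mu(g)$.

Since $G$ commutes with $W$, the constraint undergoes the same congruence as $K_0$. Their Jacobians cancel. Each of the $b$ vectors contributes $\det g(W)^{-1}$. The small eigenvalue is divided by $\mu(g)$ to first order. Therefore

$$C^*\mathfrak m=\mu(g)\,\det g(W)^{-b}\;\mathfrak m .\tag{9}$$

The flow $C^{-1}R_tC$ preserves the measure (9) and the components chosen after (4). Let $Z$ be its generator. The formulas above give

$$\mu(g)\,Z\Phi=Y_g\Phi,\qquad \mu(g)\,Z\ln\det g(W)=\mu(g').$$

The derivative of a function along a measure-preserving flow has zero integral when both are integrable. Apply this to $\Phi\,\Omega\,\det g(W)^b$:

$$E\big[Y_g\Phi+b\,\Phi\,\mu(g')+\Phi\,\mu(g)\,Z\ln\Omega\big]=0.\tag{10}$$

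The estimate that follows shows that the last term is integrable and tends to zero.

Along the flow, $K_s\mapsto L_tK_sL_t^*$, where $L_t=g(W_t)^{1/2}g(W)^{-1/2}$. Expanding $g^{\pm1/2}$ in Fourier series gives

$$\dot L_0=\frac1{\mu(g)}\sum_{p,k}\kappa_{pk}\,W^pe\,e^*W^{-k},$$

with deterministic, rapidly decreasing coefficients. Also

$$Z\ln\Omega=-4\sum_s{\rm Re}\,{\rm Tr}(\dot L_0K_sH_s).$$

With $\rho=\max_s\|H_s\|$, each term of this expansion is bounded by a constant times $|\kappa_{pk}|\,\rho\,\|K_sW^ke\|$.

Since $K_0e=0$,

$$K_sW^ke=(H_s-W^kH_0W^{-k})\,W^ke .$$

The matrix in parentheses has rank at most $b(|k|+1)$ and norm at most $2\rho$. It does not depend on the marking. Averaging over the $n$ orthonormal choices of $e$ bounds the mean of $\|K_sW^ke\|^2$ by $4b(|k|+1)\rho^2/n$.

Finally $E\rho^2=O(\ln n)$, because the eigenvalues are independent Gaussian points. Thus $E|Z\ln\Omega|=O(n^{-1/2}\ln n)$. Lemma 2 lets us pass to the limit in (10). ∎

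### C. Solution by the Schur algorithm

**Lemma 4.** If a random probability measure satisfies (8), its Verblunsky coefficients are independent and rotation invariant, with

$$|a_j|^2\sim{\rm Beta}(1,\beta_j),\qquad\beta_j=b(j+1)-1 .\tag{11}$$

*Proof.* Define an antisymmetric bracket by the Leibniz rule and

$$\{\Phi,\mu(g)\}=Y_g\Phi-\mu(g)Y_1\Phi .$$

Let $\mathcal R$ generate rotations, so that $\mathcal R\mu(g)=\mu(g')$. Use (8) for $(g,\Phi)$ and for $(1,\mu(g)\Phi)$. This gives

$$E\{\Phi,\Psi\}=-E[\Phi\,(b\mathcal R-Y_1)\Psi]\tag{12}$$

when $\Psi$ is a moment. To extend (12) to a smooth function $\Psi$ of the moments, apply it to each moment with $\Phi$ replaced by $\Phi$ times the corresponding partial derivative of $\Psi$. The second derivatives cancel by antisymmetry. Equation (12) has the form of a classical Kubo–Martin–Schwinger condition.

The bracket is the Ablowitz–Ladik bracket [19], as we now verify. Put $F_z=\mu(k_z)$ for $|z|\ne1$. The addition formula for the cotangent gives

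$$B(k_z,k_w)=-\frac i2(F_z-F_w)\Big[2+\frac{z+w}{z-w}(F_z-F_w)\Big].$$

Since $k_0=1$, substitution of (2) yields $Y_1\sigma=-i\sigma$ and

$$\{\sigma_z,\sigma_w\}=-i(\sigma_z-\sigma_w)\,\frac{z\sigma_z-w\sigma_w}{z-w}.\tag{13}$$

Outside the disk, $\sigma(w)=1/\overline{\sigma(1/\bar w)}$. Taking $w=0$ and $w\to\infty$, and writing $a=a_0$, we find

$$\{\sigma_z,a\}=-i\sigma_z(\sigma_z-a),\qquad\{\sigma_z,\bar a\}=-i(1-\bar a\sigma_z).$$

By the chain rule, $\sigma^{(1)}$ has zero bracket with $a$ and $\bar a$. It also satisfies (13), a statement that reduces to the polynomial identity

$$\begin{aligned}&(z-w)(\sigma_z+\sigma_w-a-\bar a\sigma_z\sigma_w)-(1-|a|^2)(z\sigma_z-w\sigma_w)\\&\qquad=z(\sigma_w-a)(1-\bar a\sigma_z)-w(\sigma_z-a)(1-\bar a\sigma_w).\end{aligned}$$

By induction,

$$\{a_j,a_k\}=0,\qquad\{\bar a_j,a_k\}=i(1-|a_j|^2)\delta_{jk}.$$

Equation (2) also gives $Y_1a_j=-ia_j$ and $\mathcal Ra_j=-i(j+1)a_j$. Taking $\Psi=a_j$ in (12), we obtain

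$$E\big[(1-|a_j|^2)\,\partial_{\bar a_j}\Phi\big]=\beta_j\,E[a_j\Phi].\tag{14}$$

Assume inductively that $|a_0|,\dots,|a_{j-1}|<1$ almost surely. Let $\Xi$ be a smooth function of these coefficients with compact support in the open polydisk. On its support $a_j$ is a smooth function of the moments, so $\Phi=\Xi\,a_j^k\bar a_j^l$ is allowed in (14). We get

$$(\beta_j+l)\,E[\Xi\,a_j^{k+1}\bar a_j^l]=l\,E[\Xi\,a_j^k\bar a_j^{l-1}].$$

Together with its complex conjugate, this recursion determines all conditional moments of $a_j$. Those with unequal powers vanish, and

$$E[\Xi\,|a_j|^{2l}]=\frac{l!}{(\beta_j+1)\cdots(\beta_j+l)}\,E\,\Xi .$$

These are the moments of (11). Hence $a_j$ has that law, is independent of its predecessors, and satisfies $|a_j|<1$ almost surely. ∎

## V. RESULTS

### A. Limit law of the eigenvectors

Weighting by the product in (C3) lowers each parameter $b(j+1)$ by one. Thus (11) is the law of $M/|M|$ weighted by $|M|$:

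$$E\,\Phi(\mu)=E\big[\,|M|\,\Phi(M/|M|)\,\big].\tag{15}$$

Let $\nu$ be the lift of this measure. Its law depends on neither $m$ nor $r$.

**Theorem.** Let $\gamma=m/b$ be in lowest terms, with $b\ge2$. Let $\Phi$ be a weakly continuous real function of a probability measure on the circle, and let $\varepsilon>0$. There is $c>0$ such that, in the Liouville ensemble,

$$\mathbb P\Big(\Big|\frac1N\sum_\psi\Phi(\nu_\psi)-E\,\Phi(\nu)\Big|>\varepsilon\Big)\le e^{-cN}\tag{16}$$

for all large $N$ not divisible by $b$. The sum runs over the eigenvectors of $U$.

*Proof.* By (D), we may replace the $\nu_\psi$ by the spectral measures of $U$ at the basis vectors. Suppose (16) fails. Along a subsequence with fixed $r$, a deviation larger than $\varepsilon$, of fixed sign, then has probability $e^{-o(N)}$. Condition on this event.

Normalize the $N+1$ spacings of the $t_j$ to sum to 1, and multiply them by an independent ${\rm Gamma}(N+1)$ variable. Before conditioning, this makes them independent exponentials. The path has bounded density with respect to the Markov chain of Section III B. The conditioned law therefore has relative entropy $o(N)$ with respect to $\mathbb G$.

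By Lemmas 1–4, the spectral measure at a uniformly chosen basis vector converges to $\nu$ under the conditioned law. The conditional mean of the average in (16) tends to $E\,\Phi(\nu)$, which contradicts the deviation. ∎

The exponential bound allows us to restrict the grid strongly. Suppose $K$ divides $N$, and require each of $N/K$ equal subintervals of $[0,2\pi/b)$ to contain exactly $K$ of the $t_j$. By Stirling's bounds, this event has probability at least $(e\sqrt K)^{-N/K}$.

Consecutive labels alternate, so these grids lie within $O(K)$ mean spacings of a regular grid. For $K$ large enough in terms of $b$, $\Phi$ and $\varepsilon$, but independent of $N$, the bound (16) survives the conditioning with $c/2$ in place of $c$. The limit law therefore holds for these nearly regular ensembles if $K\to\infty$, however slowly.

One consequence requires no scaling fit. The Fourier coefficient $\sum_j|\psi_j|^2e^{-ibx_j}$ has the limiting density

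$$\frac{b-1}{\pi}\,(1-|a|^2)^{b-2},\qquad|a|<1 .\tag{17}$$

### B. Linear regime

**Corollary 1.** For every $b\ge2$,

$$\tau_q^{\rm typ}=\begin{cases}(q-1)(1-q/b),&|q|\le\sqrt b,\\[2pt] q\,\alpha_\pm,&\pm q\ge\sqrt b,\end{cases}\qquad\alpha_\pm=\big(1\mp b^{-1/2}\big)^2 .\tag{18}$$

*Proof.* At fixed $\ell$, the theorem and (C1) give convergence in law of $P_q$. The law (15) is absolutely continuous with respect to that of $M/|M|$. It remains to use the almost sure spectrum of the chaos [14], whose derivation we recall.

For $|q|\le\sqrt b$, (C1) and the Borel–Cantelli lemma give $P_q\le\ell^{\xi(q)-1+o(1)}$. For $\pm q>\sqrt b$, use $P_q\le(P_{\pm\sqrt b})^{|q|/\sqrt b}$.

Conversely, (C2) and Egorov's theorem provide at least $\ell^{-1+t^2/b+o(1)}$ disjoint arcs of radius comparable to $\ell$, each of mass $\ell^{1+(1-2t)/b+o(1)}$. Each arc contains a box and meets a bounded number of boxes. Taking $t=q$, or $t\to\pm\sqrt b$, gives the matching lower bound. ∎

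Thus $D_q^{\rm typ}=1-q/b$ exactly between $q_\pm=\pm\sqrt b$. The Legendre transform is

$$f^{\rm typ}(\alpha)=1-\frac b4\Big(\alpha-1-\frac1b\Big)^2,\qquad\alpha_+\le\alpha\le\alpha_- .$$

For $b=3$ we obtain $(\alpha_+,\alpha_-,q_+)=(0.18,\,2.49,\,1.73)$. The regular-grid estimates of Ref. [6] at $N=2^{14}$ are $(0.32,\,2.28,\,2.51)$. That work reports strong finite-size effects, but our proof does not show that they account for the whole difference.

### C. Average and typical exponents

**Corollary 2.** With $q_*=(b+1)/2$,

$$\tau_q=\begin{cases}(q-1)(1-q/b),&0<q\le q_*,\\[2pt](b-1)^2/(4b),&q\ge q_* .\end{cases}\tag{19}$$

This saturation is the pre-freezing found by Fyodorov and proved by Wong for log-correlated Gibbs measures [20]. We include a proof for the weighted law (15).

*Proof.* For $q>0$ and fixed $\ell$, $P_q$ is bounded. Its mean therefore converges to $b^{1-q}J_q/\ell$, where

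$$J_q=E\big[|M|^{1-q}M(I)^q\big].$$

We must show that $J_q=\ell^{\xi(\min(q,q_*))+o(1)}$.

Hölder's inequality, with the negative moments of $|M|$, gives the upper bound for $1\le q\le q_*$ and the lower bound for $0<q\le1$. The upper bound for $q>q_*$ follows because $J_q$ decreases with $q$.

For the upper bound when $0<q<1$, write $|M|^{1-q}=|M|^{-q}\int M(dy)$ and use the weighting rule in (C1). Points $y$ within distance $\ell$ of $I$ contribute $O(\ell)$. A point at a larger distance $d$ contributes at most a constant times $d^{-2q/b}E[(M(I)/|M|)^q]$. Since $2q<b$, the integral over $y$ is bounded. Hölder's inequality and $\xi(q)\le1$ finish this case.

For the lower bound when $q>1$, put $L=\ln(1/\ell)$ and fix $0<t<q_*$. Tilt the Gaussian law by the exponential of $t$ times the mean of $X$ over $I$. The relative entropy is $t^2L/b+O(1)$. At distance $d$ from $I$, the measure $M$ is multiplied by a factor comparable to $(\ell+d)^{-2t/b}$.

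Let $\tilde E$ denote the tilted expectation. Applying (C1) to small negative moments gives

$$\tilde E\ln M(I)\ge\big(2t/b-1-1/b-o(1)\big)L .$$

For small $s>0$ we have $\xi(s)>2ts/b$. Summing $s$th moments over dyadic distances from $I$ then gives $\tilde E\ln|M|\le O(1)$.

Jensen's inequality now yields

$$\liminf\frac{\ln J_q}{L}\ge\frac{2q(t-q_*)-t^2}{b}.$$

Take $t=q$ if $q<q_*$, and let $t\to q_*$ otherwise. ∎

For positive $q$, the two sets of exponents therefore separate exactly at $\sqrt b$.

### D. Moment distribution

For $1<q<\sqrt b$, define $x_q$ as the supremum of the $s\ge1$ for which $\langle P_q^s\rangle=\ell^{s\tau_q^{\rm typ}+o(1)}$. Since $P_q^s\ge P_{qs}$, any such $s$ satisfies $s\tau_q^{\rm typ}\le\tau_{qs}$. Equations (18) and (19) give

$$x_q\le\begin{cases}\dfrac{(b-1)^2}{4(q-1)(b-q)},&1<q\le\dfrac{2b}{b+1},\\[10pt]\dfrac b{q^2},&\dfrac{2b}{b+1}\le q<\sqrt b .\end{cases}\tag{20}$$

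The relation of Ref. [8] amounts to equality here, which we have not proved. Equality would explain the divergence of $x_q$ as $q\to1$ reported in Ref. [6].

### E. Symmetry between exponents

Wherever the parabola holds, $\Delta_q=q(1-q)/b$, which is symmetric under $q\mapsto1-q$. For $|q|>\sqrt b$, the typical exponent exceeds this value by $(|q|-\sqrt b)^2/b$. Hence

$$\Delta_q^{\rm typ}=\Delta_{1-q}^{\rm typ}\quad\Longleftrightarrow\quad1-\sqrt b\le q\le\sqrt b .$$

The symmetry of the typical exponents thus ends where one of the two orders leaves the linear regime. This is the pattern seen in Ref. [6]. In the Liouville ensemble it is caused entirely by freezing.

## VI. CONCLUSION

In the Liouville ensemble, the eigenvectors of the intermediate map converge to a Gaussian multiplicative chaos for every rational parameter. The Gaussian field does not appear in the definition of the matrix. Its strength comes from the Jacobian (9), to which each of the $b$ vectors contributes one factor. This makes the linear law exact at every $b$ and fixes its range.

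We have not treated single-site moments, where $\ell$ is of order $1/N$, and we have not proved equality in (20).

The main open question is the exactly regular grid. By Lemmas 2–4, it would suffice to show that the variables describing $(U^{-1},T)$ still converge locally to $\mathbb G$. For eigenvalues, this is the picket-fence approximation used in Ref. [7]; here it is needed for the conjugate phases as well. We conjecture that it holds, and Eq. (17) offers a direct test.
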